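\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{introthm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\R{\mathbf{R}}
\def\F{\mathbf{F}}
\def\N{\mathbf{N}}
\def\O{\mathcal{O}}
\def\cQ{\mathcal{Q}}
\def\p{\mathfrak{p}}
\def\q{\mathfrak{q}}
\def\fl{\mathfrak{l}}
\def\fm{\mathfrak{m}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fc{\mathfrak{c}}
\def\bn{\mathbf{n}}
\def\Gal{\mathrm{Gal}}
\def\Hom{\mathrm{Hom}}
\def\Sel{\mathrm{Sel}}
\def\Frob{\mathrm{Frob}}
\def\Art{\mathrm{Art}}
\def\ur{\mathrm{ur}}
\DeclareMathOperator{\rk}{rk}

\title[Stable positive rank in abelian extensions]{Elliptic curves of stable positive rank\\ in abelian extensions of number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

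\begin{document}

\begin{abstract}
For every finite abelian extension $L/K$ of number fields, we construct infinitely many elliptic curves over $K$ that have the same positive rank over $K$ and over $L$. If $L/K$ is cyclic, the common rank can be taken to be $1$. This extends a theorem of Zywina on quadratic extensions, and removes the hypothesis on Shafarevich--Tate groups from a theorem of Mazur and Rubin.
\end{abstract}

\maketitle

\section*{Introduction}

Let $L/K$ be an extension of number fields. The rank stability problem asks for an elliptic curve $E/K$ with
\begin{equation}\label{stable}
\rk E(L)=\rk E(K)>0 .
\end{equation}
It comes from Hilbert's tenth problem. Poonen \cite{Po} showed that $\O_K$ is diophantine in $\O_L$ if there is such a curve of rank $1$, and Shlapentokh \cite{Sh} allowed any positive rank. Mazur and Rubin obtained the following conditional answer.

\begin{introthm}[{\cite[Theorem 1.13]{MR}}]
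Let $L/K$ be cyclic of prime degree. If the $2$-primary Shafarevich--Tate groups of all elliptic curves over $K$ are finite, then some $E/K$ has rank $1$ over both $K$ and $L$.
\end{introthm}

Unconditional results have come from combining descent with additive combinatorics. Koymans and Pagano \cite{KP} proved \eqref{stable} for $L=K(\sqrt{-1})$ when $K$ has at least $32$ real places. Alp\"oge, Bhargava, Ho and Shnidman \cite{ABHS} treated all quadratic extensions, with abelian varieties in place of elliptic curves. Zywina \cite{Zy} then found elliptic curves of stable rank $1$ for every quadratic extension. The quadratic case suffices for Hilbert's tenth problem, because diophantine definitions can be composed in towers. Property \eqref{stable} cannot be composed in this way, since one curve has to serve the whole extension.

We solve the problem for all abelian extensions of all number fields.

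\begin{introthm}\label{A}
Let $L/K$ be a finite abelian extension of number fields. There are elliptic curves $E/K$, with infinitely many different $j$-invariants, such that
$$1\le \rk E(K)=\rk E(L)\le 2 .$$
\end{introthm}

\begin{introthm}\label{B}
If in addition $L$ contains at most one quadratic extension of $K$, for instance if $L/K$ is cyclic, then the curves can be chosen with $\rk E(K)=\rk E(L)=1$.
\end{introthm}

Theorem \ref{A} applies, for example, to every cyclotomic field over $\Q$. Granting finiteness of Shafarevich--Tate groups, its bound $2$ cannot be lowered (Section 7). We do not treat non-abelian extensions.

As in \cite{Zy}, we specialize an elliptic surface with a section of infinite order at a parameter where the factors of the discriminant are essentially prime. Selmer groups are adjusted by placing auxiliary primes on the singular fibres, following Swinnerton-Dyer's method \cite{CSS}. Their parities are compared through Lagrangian subspaces, as in \cite{KMR} and \cite{Yu}. Two further ingredients are needed.

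First, if $\Gal(L/K)$ is not cyclic, an auxiliary prime that lowers the Selmer group of one character also disturbs many unrelated characters. We use chains of primes, linked by residue symbols. A chain acts on the characters that are trivial on a chosen subgroup and has no effect on the others (Proposition \ref{chain}).

Second, characters of odd order impose non-abelian Chebotarev conditions on the prime factors of the discriminant. Over $\Q$, linear patterns of such primes were counted by Frei, K\"onig and Tinkov\'a \cite{FKT}. We deduce the case we need over any number field from the work of Kai \cite{Kai} (Theorem \ref{primes}).

Sections 1 and 2 describe the surface and the local conditions of its twists. Section 3 contains the analytic input. Section 4 sets up the Selmer structures, Section 5 minimizes them, and Section 6 realizes them on fibres of the surface. Section 7 gives an example.

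\section{An elliptic surface and its twists}

Fix $k\in K\setminus\{0,\pm1\}$, and put
$$f_1=r,\quad f_2=r+(k-1)s,\quad f_3=s,\quad f_4=r-s,\quad f_5=r+ks .$$
Then $f_1f_2=f_4f_5+ks^2$. The curve
$$E_{r,s}:\ y^2=x(x+f_4f_5)(x-ks^2)$$
has discriminant $16(kf_1f_2f_3^2f_4f_5)^2$, and it carries the point $P=(sf_5,\,rsf_5)$.

Let $t_A,t_B,t_C$ be the points of order $2$, with abscissae $\theta_A=0$, $\theta_B=-f_4f_5$, $\theta_C=ks^2$. We identify every $E_{r,s}[2]$ with $T=\{0,t_A,t_B,t_C\}$. Put
$$(t_1,\dots,t_5)=(t_A,t_A,t_B,t_C,t_C),\qquad (d_1,\dots,d_5)=(k,k,1,-k,-k).$$
Consider a prime at which $2$, $k$, $k\pm1$ and the $f_j$ with $j\ne i$ are units, while $f_i$ has valuation $a>0$. There the reduction has type $I_{2a}$, or $I_{4a}$ if $i=3$. It is split exactly when $d_i$ is a square, and $t_i$ is the point of order $2$ with nonsingular reduction.

The form $f_i$ vanishes at $\bn_i$, where
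$$\bn_1=(0,1),\quad \bn_2=(1-k,1),\quad \bn_3=(1,0),\quad \bn_4=(1,1),\quad \bn_5=(-k,1).$$
For $j\neq i$, the number $c_{ij}=f_j(\bn_i)$ is one of $1,k,k-1,k+1$, up to sign.

\begin{lem}\label{point}
The point $P$ has infinite order for all but finitely many $(r:s)\in\mathbf P^1(K)$.
\end{lem}

\begin{proof}
The surface is rational, with one fibre $I_4$ and four fibres $I_2$. The section $P$ does not meet the zero section. It meets non-identity components only over $f_1f_3f_5=0$, and on the $I_4$ fibre its component is adjacent to the identity component. By Shioda's formula \cite{Shi}, its height is $2-\frac34-\frac12-\frac12>0$. Now apply Silverman's specialization theorem \cite{Si}.
\end{proof}

Write $\Gal(L/K)=\Gamma\times\Delta$, with $\Gamma$ a $2$-group and $|\Delta|$ odd, and let $F=L^\Gamma$. We regard characters of $\Gamma$ as characters of $G_K$ trivial on $\Delta$.

\begin{defn}
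Let $\psi$ be a character of $\Gamma$ and $E=E_{r,s}$. Let $\zeta_\psi$ generate the group $\pm\psi(\Gamma)$, and put $O=\Z[\zeta_\psi]$ and $\pi=1-\zeta_\psi$. We write $E^\psi$ for the twist of $E\otimes O$ by $\psi$, in the sense of \cite{MRS}.
\end{defn}

This is an abelian variety over $K$ with an action of $O$. The map $t\mapsto t\otimes(2/\pi)$ identifies $T$ with $E^\psi[\pi]$. If $\psi^2=1$, then $\pi=2$ and $E^\psi$ is the usual quadratic twist. Decomposing $E(L)\otimes\Q$ under $\Gamma$ shows that
\begin{equation}\label{decomp}
\rk E(L)=\rk E(F)\quad\text{if $E^\psi(F)$ is finite for all $\psi\ne1$.}
\end{equation}
Characters with the same kernel are Galois conjugate, and give the same variety and the same Selmer groups.

\section{Local conditions and quadratic forms}

In this section $K_v$ is a completion of $K$ or of $F$, and $E=E_{r,s}$ is defined over $K_v$. Groups of square classes are written additively. Put $H=K_v^\times/2$, so that $H^1(K_v,T)=H\otimes T$. The Tate pairing is the product of the Hilbert symbol and the Weil pairing. A subspace equal to its orthogonal complement is called \emph{Lagrangian}.

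For $z\in H\otimes T$ and $t\ne0$, let $z^t\in H$ be the Weil pairing of $z$ with $t$. Thus $z^t=0$ if and only if $z\in H\otimes t$. We use the same notation for global classes. At an odd prime, $H^\ur$ is the group of classes of units.

Let $\ell(E,\psi)\subset H\otimes T$ be the Kummer image of $E^\psi(K_v)/\pi$. If $\psi^2=1$ on $G_{K_v}$, it is the Kummer image of the corresponding quadratic twist of $E$. At an odd prime where $E$ has good reduction and $\psi$ is unramified, it is $H^\ur\otimes T$.

\begin{lem}\label{lagr}
The space $\ell(E_{r,s},\psi)$ is Lagrangian, and is locally constant in $(r,s)$.
\end{lem}

\begin{proof}
We argue as in the proof of self-duality for $\pi$-descent in \cite[\S2]{Yu}. The roots of unity act on the power basis of $O$ by signed permutations. So the product polarization descends to $E^\psi$, and the Kummer image $\ell_2$ for multiplication by $2$ is Lagrangian. The inclusion $T\to E^\psi[2]$ is adjoint to $2/\pi:E^\psi[2]\to T$. On cohomology, $\ell(E,\psi)$ is the preimage of $\ell_2$ under the first map and its image under the second. Hence it is Lagrangian.

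By smoothness, a point of $E^\psi(K_v)$ deforms to nearby fibres. Its Kummer class is locally constant by Krasner's lemma. So the nearby spaces contain $\ell(E,\psi)$, and they have the same dimension.
\end{proof}

\begin{lem}\label{tate}
Suppose that $v$ is odd, $\psi$ is unramified, and $E$ has reduction $I_n$ with $n>0$. Let $t$ be the point of order $2$ with nonsingular reduction. Put $\zeta=\psi(\Frob_v)$ in the split case and $\zeta=-\psi(\Frob_v)$ otherwise. Write $\ell=\ell(E,\psi)$.
\begin{enumerate}
\item[(a)] If $\zeta=1$, then $\ell=H\otimes t$.
\item[(b)] If $\zeta=-1$ and $n\equiv2\pmod 4$, then $\ell\cap(H^\ur\otimes T)=\ell\cap(H\otimes t)=H^\ur\otimes t$.
\item[(c)] In all other cases $\ell=H^\ur\otimes T$.
\end{enumerate}
\end{lem}

\begin{proof}
Note that $n$ is even and $\dim\ell=2$. The variety $E^\psi$ is the twist by $\zeta$ of a Tate curve tensored with $O$, and $t$ corresponds to $-1$.

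In (a), for $u\in K_v^\times$ we have $u\otimes1=\pi(\sqrt u\otimes 2/\pi)$. This point has class $u\otimes t$.

In (c), Frobenius acts on the component group $O/nO$ by $\zeta$, and the $2$-part of $n$ does not divide $\zeta-1$. So the component of a rational point is divisible by $\pi$. The point itself is then divisible by $\pi$ over $K_v^\ur$, and its class is unramified.

In every case the uniformization over $K_v^\ur$ gives $\ell\subset H\otimes t+H^\ur\otimes T$. Taking complements, we get $H^\ur\otimes t\subset\ell$. In (b), $\ell$ is the Kummer image of a nonsplit curve. Let $z$ be the class of a point of order $2$ other than $t$. It is ramified, because the two roots that collide differ by an element of odd valuation $n/2$. Also $z^t\ne0$, because the node is nonsplit. As $\ell$ is spanned by $z$ and $H^\ur\otimes t$, (b) follows.
\end{proof}

Put $b_t=\prod_{t'\ne t}(\theta_t-\theta_{t'})$. Modulo squares,
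\begin{equation}\label{bt}
b_A=-kf_4f_5,\qquad b_B=f_1f_2f_4f_5,\qquad b_C=kf_1f_2 .
\end{equation}
Let $q_E(z)\in\F_2$ be the invariant of the conic
$$(\theta_B-\theta_C)z^{t_A}X^2+(\theta_C-\theta_A)z^{t_B}Y^2+(\theta_A-\theta_B)z^{t_C}Z^2=0 .$$
In terms of Hilbert symbols,
$$q_E(z)=(z^{t_A},z^{t_B})+(z^{t_A},b_B)+(z^{t_B},b_A),\qquad q_E(u\otimes t)=(u,b_t).$$
So $q_E$ is a quadratic form whose polar form is the Tate pairing. A Lagrangian on which it vanishes is called a \emph{$q$-Lagrangian}.

\begin{lem}\label{quad}
Suppose that $\psi^2=1$ on $G_{K_v}$. Then $\ell(E,\psi)$ is a $q$-Lagrangian. If $v$ is finite and $E$ has good reduction, then $\ell(E,1)\cap\ell(E,\psi)$ has even codimension in $\ell(E,1)$.
\end{lem}

\begin{proof}
Let $\psi$ correspond to $d\in K_v^\times$. A point of the twist with $y\ne0$ has $z^t=d(x-\theta_t)$, and then $(1,1,1)$ lies on the conic. Such points represent all classes.

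For $d$ a nonsquare, the codimension equals $\delta=\dim E(K_v)/\N E(K_v(\sqrt d))$ by \cite[Proposition 7]{Kr}. The Kramer--Tunnell formula, proved in all cases in \cite{DD}, states that $(-1)^\delta$ is the product of the root numbers of $E$ and of its twist, times the symbol $(-\mathrm{disc}\,E,d)$. For good reduction these root numbers are $1$ and $(-1,d)$. Since the discriminant is a square, $\delta$ is even.
\end{proof}

We shall use the following fact \cite[\S2]{KMR}. If $U,\ell,\ell'$ are $q$-Lagrangians in a nondegenerate quadratic space, then
\begin{equation}\label{parity}
\dim (U\cap\ell)-\dim(U\cap\ell')\equiv\dim \ell/(\ell\cap\ell')\pmod 2 .
\end{equation}

\section{Prime values with Chebotarev conditions}

Let $L_0/K$ be a finite abelian extension containing $F$ and the Hilbert class field of $K$. Let $M\supset F$ be a finite Galois extension of $K$ such that $V=\Gal(M/F)$ is killed by $2$. Assume that no nontrivial character of $V$ is fixed by $\Delta$.

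Let $S$ be a finite set of places of $K$. Assume that it contains the archimedean places, the primes of norm less than $5$, the primes ramified in $L_0M$, and those where one of $2,k,k\pm1$ is not a unit.

\begin{thm}\label{primes}
Let $g_1,\dots,g_5\in V$. For $v\in S$, let $(r_v,s_v)\in K_v^2$ be a point where no $f_i$ vanishes. Suppose that
\begin{equation}\label{artin}
\prod_{v\in S}\Art_v\big(f_i(r_v,s_v)\big)=1\ \text{ in }\Gal(L_0/K)\qquad(1\le i\le5).
\end{equation}
Then there is $(r,s)\in\O_{K,S}^2$ with the following properties.
\begin{enumerate}
\item It is as close as we wish to $(r_v,s_v)$ at the finite places of $S$, and, after scaling by a positive number, at the archimedean places.
\item The $f_i(r,s)$ generate distinct primes $\p_i$ of $\O_{K,S}$, outside any given finite set.
\item Each $\p_i$ splits completely in $L_0$, and some prime of $F$ above it has Frobenius $g_i$.
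\end{enumerate}
\end{thm}

We use two theorems of Kai, valid over every number field. They are \cite[Theorems 1.1 and 2.2]{Kai}, in the general form for convex regions and fractional ideals. Here $\Lambda$ is the von Mangoldt function on ideals, from which we discard the negligible proper prime powers.

\smallskip
(K1) Let $\phi_1,\dots,\phi_m$ be polynomials of degree one over $\O_K$, with fixed pairwise non-proportional linear parts and constant terms $O(N)$. Sum $\prod\Lambda(\phi_i)$ over the lattice points of a convex subset of the cube of side $N$. The result is the volume times $(\mathrm{res}_{1}\zeta_K)^{-m}\prod_p\beta_p$, where the $\beta_p$ are the usual local densities, with an error that is $o(1)$ times the volume of the cube.

\smallskip
(K2) Let $\fb$ be a fractional ideal of $F$, and $Q=\exp((\log N)^{1/10})$. Let $\Lambda_Q$ be the Cram\'er model. It equals a constant of size $\log Q$ on ideals prime to all rational primes below $Q$, and $0$ on other ideals. Then $\gamma\mapsto(\Lambda-\Lambda_Q)(\gamma\fb^{-1})$ tends to $0$ in every Gowers norm on the cube of side $N$ in $\fb$.

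\smallskip
By the converse to the inverse theorem (see \cite[\S11]{GT}), the function in (K2) has mean $o(1)$ against polynomial nilsequences of bounded complexity. This remains true on fixed residue classes and on dilates of a fixed Jordan measurable region.

\begin{proof}[Proof of Theorem \ref{primes}]
\emph{Step 1: normalization.} Identify $\O_K$ with $\Z^d$. By \eqref{artin}, there are $S$-units $\kappa_i$ with the same valuations as the $f_i(r_v,s_v)$. Put $W=\prod_{p\le w}p^a$, with $a$ large and fixed. By strong approximation, choose $(r_*,s_*)\in\O_{K,S}^2$ close to $(r_v,s_v)$ at the finite places of $S$, so that the integers $h_i=f_i(r_*,s_*)/\kappa_i$ are prime to $W$.

Fix a small $\epsilon>0$. Let $B_i\subset K\otimes\R$ be a much smaller box centred at $(\epsilon f_i(r_v,s_v)/\kappa_i)_{v\mid\infty}$. Let $N$ be a large rational prime, and let $1_i$ be the indicator function of $NB_i$. If $y\in NB_i$ and $h_i+Wy$ is prime, then this prime splits in $L_0$, by \eqref{artin} and reciprocity.

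Put $\nu_i(y)=c_W\Lambda(h_i+Wy)$, with $c_W$ chosen to give mean $1$. We let $N\to\infty$ and then $w\to\infty$. By (K1), products of the $\nu_i$ along any fixed system of pairwise non-proportional forms have mean $1+o(1)$ on convex bodies. Indeed, the local factors at $p\le w$ are absorbed by $c_W$, and the others are $1+O(p^{-2})$. In particular, $(\nu_i-1)1_i$ is $o(1)$ in every Gowers norm.

For a character $\eta$ of $V$, put $\lambda_\eta(\mathfrak n)=\sum_{\N_{F/K}\fa=\mathfrak n}\eta(\fa)$ and
$$\phi_{i,\eta}(y)=1_i(y)\,\nu_i(y)\,\lambda_\eta(h_i+Wy).$$

\emph{Step 2: if $\eta\ne1$, then $\|\phi_{i,\eta}\|_{U^4}=o(1)$.} Embed the box in $\Z$ by the linear Freiman isomorphism given by expansion in base $10N$. The function $|\Delta|^{-1}|\phi_{i,\eta}|$ is bounded by $1+(\nu_i-1)1_i$. The inverse theorem for the $U^4$-norm holds for functions with a majorant that is sufficiently close to $1$ in a higher Gowers norm \cite[\S5]{DK}. So it suffices to prove, for fixed $w$, that
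\begin{equation}\label{corr}
\sum_y\phi_{i,\eta}(y)\Phi(y)=o(N^d),
\end{equation}
uniformly over nilsequences $\Phi$ of bounded complexity.

Up to a constant factor and a negligible error, this is the sum of $\Lambda(\fa)\eta(\fa)\Phi(y)$ over pairs $(y,\fa)$ with $y\in NB_i$ and $\N_{F/K}\fa=(h_i+Wy)$. Write
$$\fa=\gamma\fb^{-1},\qquad h_i+Wy=\beta\,\N_{F/K}\gamma .$$
Here $\fb$ runs over representatives of the ideal classes of $F$. The element $\beta$ runs over the finitely many generators of $\N_{F/K}\fb^{-1}$ modulo norms of units. Then $\gamma$ is determined up to units of relative norm one.

These units are cocompact in the norm-one subgroup of $(F\otimes\R)^\times$. So, up to a negligible set, $\gamma$ runs over certain residue classes in a dilate of a fixed bounded Jordan measurable region. After refining the classes and fixing signs, $\eta(\fa)$ is constant. On each class $y$ is a polynomial in $\gamma$, so $\Phi(y)$ is a polynomial nilsequence in $\gamma$. By (K2) we may replace $\Lambda$ by $\Lambda_Q$.

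Now collect the terms with the same $y$, and take absolute values. With $X\asymp N^d$, the standard upper bound for nonnegative multiplicative functions bounds the sum by
$$\log Q\sum_{\substack{\N\mathfrak n\le X\\ \mathfrak n\text{ prime to all }p<Q}}|\lambda_\eta(\mathfrak n)|
\ \ll\ \frac{X\log Q}{\log X}\exp\Big(\sum_{Q\le\N\p\le X}\frac{|\lambda_\eta(\p)|}{\N\p}\Big).$$
By the Chebotarev density theorem, the mean of $|\lambda_\eta(\p)|$ over primes is
$$\mu=\frac1{|\Delta||V|}\sum_{g\in V}\Big|\sum_{\delta\in\Delta}\eta(\delta g)\Big| .$$
Since $\eta$ is not $\Delta$-invariant, $\mu<1$. So the bound is $X(\log Q/\log X)^{1-\mu+o(1)}$, which proves \eqref{corr}. (Such a saving from absolute values is familiar for Hecke eigenvalues \cite{EMS}.)

\emph{Step 3: counting.} Put
$$G_i=\frac1{|\Delta||V|}\sum_\eta\eta(g_i)\phi_{i,\eta}.$$
This is $1_i\nu_i$ times the proportion of primes of $F$ above $h_i+Wy$ with Frobenius $g_i$. So $0\le G_i\le\nu_i$, and $\|G_i-|V|^{-1}1_i\|_{U^4}=o(1)$ by Step 2.

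View these functions on $\O_K/N$ through a fundamental cube centred at $0$. Consider the forms $y_i=\sum_{j\ne i}\kappa_i^{-1}c_{ji}x_j$ on $(\O_K/N)^5$. They parametrize uniformly the solutions modulo $N$ of the linear relations among the $f_i/\kappa_i$. The functions $\nu_i(y_i)$ satisfy the linear forms condition for the complete $4$-uniform hypergraph on five vertices. To see this, cut the domain into convex pieces on which reduction modulo $N$ is affine, and use Step 1.

Under this condition, the counting lemma \cite[Theorem 2.17]{CFZ} allows nonnegative functions bounded by the $\nu_i$ to be replaced by $[0,1]$-valued functions that are $o(1)$-close in cut norm. The cut norm is at most the $U^4$-norm. Hence
$$\mathbf E\prod_iG_i(y_i)=|V|^{-5}\,\mathbf E\prod_i1_i(y_i)+o(1)\gg1 .$$
As $\epsilon$ is small, the relations among the $y_i\in NB_i$ hold in $\O_K$ itself. So $\kappa_i(h_i+Wy_i)=f_i(r,s)$ for some $(r,s)\in\O_{K,S}^2$, and this point satisfies (1) and (3). Solutions with a repeated prime, or with a prime in a given finite set, contribute $o(1)$.
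\end{proof}

\section{Selmer structures}

\subsection*{An initial curve}
Every curve $y^2=\prod(x-\theta_t)$ with a point $(x,y)$, $y\ne0$, belongs to our family for some $k$. Indeed, take $r=y/(x-\theta_A)$, $r+ks=y/(x-\theta_B)$ and $s=y/(x-\theta_C)$. The curve $y^2=x^3-x$ has good reduction at odd primes, and $y^2=x(x+1)(x+16)$ has good reduction at $2$. By weak approximation we may therefore fix $k$ so that:
\begin{itemize}
\item at each finite $v$ ramified in $L$, some $E_{r_v,s_v}/K_v$ has good reduction;
\item $k$ has valuation $1$ at a prime unramified in $L$, so that $\pm k$ are not squares in $L$.
\end{itemize}

Let $L_0$ be generated by $L$, the Hilbert class field of $K$, and the square roots of $-1,k,k-1,k+1$. Let $C\subset K^\times/2$ consist of the classes that become squares in $L_0$. It contains all $d_i$ and $c_{ij}$.

Take a set $S_0$ as in Section 3, with $M=F$, such that $\O_{K,S_0}$ and $\O_{F,S_0}$ are principal. Choose local points at $S_0$, with good reduction at the primes ramified in $L$.

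For every $i$ and every $g\in\Gal(L_0/K)$, add a new prime $\fl_{i,g}$ with Frobenius $g$. At this prime take a local point congruent to $\bn_i$ at which $f_i$ has valuation $1$. Add one more prime of this kind for each $i$, so that \eqref{artin} holds. Call the resulting set $S_1$.

Theorem \ref{primes} gives a point $(r_0,s_0)$ approximating these local points. Put $E_0=E_{r_0,s_0}$ and $\xi_i=f_i(r_0,s_0)$, and let $\p_i$ be the prime generated by $\xi_i$.

\subsection*{Auxiliary primes}
Let $R=\F_2[\Delta]$, with the involution $\delta^*=\delta^{-1}$. It is a product of fields. Put $e_0=\sum_\delta\delta$ and $e'=1-e_0$. For a finite set $S\supset S_0$ of places of $K$, put
$$H_v=(F\otimes_KK_v)^\times/2,\qquad H_S=\bigoplus_{v\in S}H_v,\qquad U_S=\O_{F,S}^\times/2 .$$
By class field theory, $U_S$ is a Lagrangian subspace of $H_S$ for the sum $\langle\ ,\ \rangle$ of the Hilbert symbols. Since $|\Delta|$ is odd, applying $e_0$ recovers the corresponding groups, pairings and Kummer images over $K$.

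We use the Hermitian pairing
$$[x,y]=\sum_{\delta\in\Delta}\langle x,\delta y\rangle\,\delta\in R,$$
and its analogue on $H_S\otimes T$. It is $R$-linear in $x$. A subscript indicates the places over which we sum.

\begin{lem}\label{dirichlet}
Let $b\in\prod_{v\in S}(F\otimes K_v)^\times$. There is $x\in F^\times$ with the same class in $H_S$ as $b$, generating a prime of $\O_{F,S}$ above a prime $\q$ of $K$ that splits completely in $F$, such that $\Frob_\q=\Art(b)^{-1}$ in $\Gamma$. We have $U_{S\cup\{\q\}}=U_S\oplus Rx$. For $u\in U_S$ we have $[u,x]_\q=[u,b]_S$, and this vanishes if and only if $u=0$ in $H_\q$.
\end{lem}

\begin{proof}
Take a prime of degree one in a suitable ray class of $F$, and use reciprocity.
\end{proof}

Apply the lemma five times, starting from $S_1\cup\{\p_1,\dots,\p_5\}$ and adjoining each new prime. Each time, let $b$ be a nonsquare unit of $K_{\p_i}$ at every $\p_i$, and $1$ at all other places. We obtain elements $\varpi_1,\dots,\varpi_5$ and primes $\fm_1,\dots,\fm_5$ that split completely in $L$. At $\fm_j$, the group $C$ and the $\varpi_l$ with $l\ne j$ are trivial, and every $\xi_i$ is a nonsquare.

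Put $t'_j=t_C$ for $j\le3$ and $t'_j=t_A$ for $j=4,5$, so that $t_j'\ne t_j$. Put $\omega_C=e_0\varpi_1$ and $\omega_A=e_0\varpi_4$. Both are nonsquare units at every $\p_i$. Define an $R$-module $U_0$ by
$$e_0U_0=\langle C,\xi_1,\dots,\xi_5,\omega_A,\omega_C\rangle,\qquad e'U_0=\bigoplus_je'R\varpi_j .$$

\begin{defn}
Let $i\in\{1,3,4\}$. A prime $\q\notin S_1\cup\{\p_1,\dots,\p_5\}$ is \emph{compatible} with the type $t_i$ if it splits completely in $F$, $d_i$ is a square at $\q$, and the four numbers $c_{ij}\xi_j$ ($j\ne i$) have the same square class at $\q$. It is \emph{admissible} if moreover it is not one of the $\fm_j$, and $\omega_A$, $\omega_C$ and $e'U_0$ vanish in $H_\q$.
\end{defn}

The $\fm_j$ are compatible with every type. Admissible primes exist for every type $t_i$ and every prescribed Frobenius $\sigma\in\Gamma$. Indeed, by the choice of $k$, we can extend $\sigma$ to $L_0$ so as to fix $\sqrt{d_i}$. Valuations at the $\p_j$ and $\fm_j$ show that the remaining symbols can be prescribed independently, and Chebotarev's theorem applies.

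\begin{defn}
A \emph{configuration} is a finite set $\cQ$ of primes, each with one type. It consists of the $\fm_j$, with types $t'_j$, and of admissible primes. Put $S=S_1\cup\{\p_1,\dots,\p_5\}\cup\cQ$. For a character $\psi$ of $\Gamma$, define Lagrangian submodules $\ell_v(\psi)\subset H_v\otimes T$ as follows.
\begin{itemize}
\item For $v\in S_1$, take the Kummer image of $E_0^\psi$.
\item For $v=\p_i$, take $(e_0H_v\otimes t_i)\oplus(e'H_v^\ur\otimes T)$.
\item For $v\in\cQ$ of type $t$, take $H_v\otimes t$ if $\psi(\Frob_v)=1$, and $H_v^\ur\otimes T$ otherwise.
\end{itemize}
Put $\ell(\psi)=\bigoplus_{v\in S}\ell_v(\psi)$ and $X_\psi=(U_S\otimes T)\cap\ell(\psi)$.
\end{defn}

All later auxiliary primes are constrained on $U_0$. So we need to know how $X_\psi$ meets $U_0\otimes T$. Put
$$Y=\bigoplus_je'R\varpi_j\otimes t'_j .$$

\begin{lem}\label{odd}
We have $e'X_\psi\cap(U_0\otimes T)=Y$. The $R$-module $X_\psi$ is isomorphic to its dual.
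\end{lem}

\begin{proof}
The elements of $Y$ satisfy all the local conditions. The conditions at the $\fm_j$ give the opposite inclusion.

Work in the Grothendieck group of $R$, where permutation modules are self-dual. By the unit theorem, $U=U_S\otimes T$ has the class of a permutation module. So does each $\ell_v(\psi)$. For finite $v\in S_1$, this holds because the cokernel and the kernel of $\pi$ on $E_0^\psi(F\otimes K_v)$ differ by the class of a free module. At the other places it is clear. Since $U$ and $\ell=\ell(\psi)$ are Lagrangian, it follows that $[U]=[\ell]=[\ell^\vee]$. Now use the exact sequence $0\to X_\psi\to U\to\ell^\vee\to X_\psi^\vee\to0$.
\end{proof}

For $z\in e_0X_\psi$, let $\tau_i\in\{0,t_i\}$ be its valuation at $\p_i$. The classes $\omega_A\otimes t_A$ and $\omega_C\otimes t_C$ satisfy all the local conditions except those at the $\p_i$. Pairing them with $z$, reciprocity gives
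\begin{equation}\label{degree}
\tau_1+\dots+\tau_5=0 .
\end{equation}

\begin{lem}\label{even}
The space $I_\psi=e_0X_\psi\cap(U_0\otimes T)$ has dimension at most $3$ if $\psi=1$, and at most $2$ otherwise.
\end{lem}

\begin{proof}
For $z\in I_\psi$, the valuation at $\fl_{i,g}$ is also $\tau_i$. By \eqref{degree}, the vectors $(\tau_i)$ span a space of dimension at most $3$. If $\psi$ has order $2$, Lemma \ref{tate}(c) at a prime $\fl_{3,g}$ with $\psi(g)=-1$ gives $\tau_3=0$, and the dimension is at most $2$. If $\psi$ has order at least $4$, take $g$ with $\psi(g)$ of order $4$. The same lemma then gives $\tau_i=0$ for all $i$.

Suppose that all $\tau_i$ vanish. The conditions at $\fm_1$ and $\fm_4$ give
$$z=c+\omega_A\otimes\tau+\omega_C\otimes\tau',\qquad c\in C\otimes T,\quad \tau\in\{0,t_A\},\quad\tau'\in\{0,t_C\}.$$
As $c$ is trivial at $\p_i$, we have $\tau+\tau'\in\{0,t_i\}$ for all $i$. Hence $\tau=\tau'=0$.

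Apply Lemma \ref{tate}(a),(b) at $\fl_{1,g}$ and $\fl_{4,g}$. The quadratic characters $c^{t_A}$ and $c^{t_C}$ vanish on every $g$ with $\psi(g)=\pm1$. So $c=0$ if $\psi^2=1$, and otherwise $c$ lies in a space of dimension $2$.
\end{proof}

\subsection*{Parity}
Let $q$ be the sum of the local forms $q_{E_0}$ on $e_0H_S\otimes T$. By reciprocity, $e_0U_S\otimes T$ is a $q$-Lagrangian. The spaces $e_0\ell_v(\psi)$ are $q$-Lagrangians for $v=\p_i$, by Lemmas \ref{tate}(a) and \ref{quad}. They are also $q$-Lagrangians for $v\in\cQ$, because \eqref{bt} shows that $b_t$ is a square at primes compatible with $t$.

If $\psi^2=1$, then all of $e_0\ell(\psi)$ is a $q$-Lagrangian. The parity of the codimension of $e_0\ell_v(1)\cap e_0\ell_v(\psi)$ is a linear function of such $\psi$. At primes ramified in $L$ it is zero, by Lemma \ref{quad}. At other places it depends only on the value of $\psi$ at a generator of the decomposition group. So, by \eqref{parity}, the function $\psi\mapsto\dim e_0X_\psi\bmod 2$ is affine on $\Hom(\Gamma,\pm1)$.

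An admissible prime with Frobenius $\sigma$ changes this function by the indicator function of $\psi(\sigma)=1$. These indicators span the affine functions. We can therefore choose a configuration with the following two properties.
\begin{itemize}
\item It contains an admissible \emph{reference prime} $\q(t,\sigma)$ for every type $t$ and every Frobenius $\sigma\in\Gamma$.
\item The number $\dim e_0X_\psi$ is even for all $\psi$ of order $2$. Under the hypothesis of Theorem \ref{B}, it is also odd for $\psi=1$.
\end{itemize}

Now let $\psi$ have order at least $4$, and fix $g$ with $\psi(g)$ of order $4$. On $\ell_1=\bigoplus_{v\in S_1}e_0\ell_v(\psi)$ the form $q$ is linear. It is nonzero on the summand at $\fl_{1,g}$, because that summand is unramified while $b_C$ has odd valuation. Its kernel $\ell_0$ lies in exactly two $q$-Lagrangians of $e_0H_{S_1}\otimes T$.

Replace $\ell_1$ by one of these two, and call the resulting condition and Selmer group $\ell^\sharp(\psi)$ and $X_\psi^\sharp$. By \eqref{parity}, we can make the choice so that $\dim e_0X_\psi^\sharp$ is even. We keep this choice when the configuration is enlarged. If $\psi^2=1$, put $\ell^\sharp(\psi)=\ell(\psi)$ and $X^\sharp_\psi=X_\psi$. In all cases $e'X_\psi^\sharp=e'X_\psi$.

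\begin{lem}\label{sharp}
For every configuration, $X_\psi\subset X_\psi^\sharp$ and $e_0X_\psi^\sharp\cap(U_0\otimes T)=I_\psi$.
\end{lem}

\begin{proof}
We may assume that $\psi$ has order at least $4$. If $z\in e_0X_\psi$, then $q(z)=0$, and the places outside $S_1$ contribute nothing. So the $S_1$-component of $z$ lies in $\ell_0$. This proves the inclusion.

Let $z\in e_0X_\psi^\sharp\cap(U_0\otimes T)$, and put $\fl=\fl_{1,g^2}$. By Lemma \ref{quad}, $e_0\ell_\fl(\psi)\subset\ell_0$. Since $z$ is orthogonal to $\ell_0$, it satisfies the original condition at $\fl$.

The class $z^{t_A}$ is a combination of $C,\xi_3,\xi_4,\xi_5,\omega_A,\omega_C$, all of which are squares at $\fl$. By Lemma \ref{tate}(b), $z$ is unramified at $\fl$. Hence it is unramified at $\fl_{1,g}$, and so orthogonal to the summand of $\ell_1$ there. That summand and $\ell_0$ span $\ell_1$. Thus $z\in X_\psi$.
\end{proof}

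\section{Chains of primes}

We now change $X_\psi^\sharp$ only for the characters trivial on a given subgroup $\Gamma'\subset\Gamma$. Choose types $t\ne t'$, elements $h,h'\in H_S$ orthogonal to $U_0$, and $\lambda\in R$. Put
$$\alpha=h\otimes t,\qquad\beta=h'\otimes t',\qquad\lambda'=\lambda^*+[\alpha,\beta]^* .$$

\begin{prop}\label{chain}
The configuration can be enlarged with the following effect.
\begin{enumerate}
\item If $\psi|_{\Gamma'}\ne1$, then $X_\psi^\sharp$ is unchanged up to $R$-isomorphism.
\item If $\psi|_{\Gamma'}=1$, then the new $X_\psi^\sharp$ is isomorphic to the module of triples $(u,\rho,\rho')\in(U_S\otimes T)\times R^2$ such that
\begin{equation}\label{triple}
u+\rho\alpha+\rho'\beta\in\ell^\sharp(\psi),\qquad[u,\beta]=\rho\lambda,\qquad[u,\alpha]=\rho'\lambda' .
\end{equation}
\item The parity of $\dim e_0X_\psi^\sharp$ is unchanged for every $\psi$.
\end{enumerate}
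\end{prop}

\begin{proof}
Choose generators $\sigma_1,\dots,\sigma_m$ of $\Gamma'$, with $m\ge2$ and $\sigma_1=\sigma_m=1$. Using Lemma \ref{dirichlet}, we add primes $\fc_1,\dots,\fc_m$ of type $t$, with elements $x_j$. Then we add primes $\fa_1,\dots,\fa_m$ of type $t'$, with elements $y_i$. Their components at $S$ are as follows.
\begin{itemize}
\item For $j<m$, the component of $x_j$ is an inverse uniformizer at one prime above $\q(t,\sigma_j)$, and is $1$ elsewhere. For $i>1$, define that of $y_i$ in the same way from $\q(t',\sigma_i)$.
\item The components of $x_m$ and $y_1$ are lifts of $h$ and $h'$ with trivial Artin symbol in $\Gamma$.
\end{itemize}
Such lifts exist. Since $h$ and $h'$ are orthogonal to $C$, any lifts have symbols in $\Gamma^2$. These can be corrected by squares at the reference primes.

Thus $\fc_i$ and $\fa_i$ have Frobenius $\sigma_i$. At each new prime, the symbols of $U_0$ are either trivial or equal to those at a reference prime of the same type. So the new primes are admissible. They come in pairs with equal Frobenius, and (3) follows from \eqref{parity}.

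Put $\Lambda_{ji}=[x_j,y_i]_{\fa_i}$ and $\Lambda'_{ij}=[y_i,x_j]_{\fc_j}$. Reciprocity gives
\begin{equation}\label{recip}
\Lambda_{ji}+(\Lambda'_{ij})^*=[x_j,y_i]_S .
\end{equation}
Through the unit components of $y_i$ above $\fc_j$, we can prescribe either one of these two symbols. We require
$$\Lambda'_{ij}=\delta_{ij}+\delta_{i,j+1}\quad(i>1),\qquad\Lambda_{ji}=\delta_{ij}+\delta_{i,j+1}\quad(j<m),\qquad\Lambda_{m1}=1+\lambda .$$
This is consistent, since $[x_j,y_i]_S=0$ when $i>1$ and $j<m$. By \eqref{recip}, $\Lambda'_{1m}=1+\lambda'$.

Fix $\psi$, and call $i$ \emph{active} if $\psi(\sigma_i)=1$. Write a class as $z=z_1\otimes t+z_2\otimes t'$. The new conditions force $z_1$ to be unramified at the $\fa_i$, and $z_2$ at the $\fc_j$. So
$$z_1=u_1+\sum_j\rho_jx_j,\qquad z_2=u_2+\sum_i\rho'_iy_i,\qquad u=u_1\otimes t+u_2\otimes t'\in U_S\otimes T .$$
If $i$ is inactive, the conditions at $\fc_i$ and $\fa_i$ say that $\rho_i=\rho'_i=0$. If $i$ is active, the terms supported at its reference primes lie in $\ell^\sharp(\psi)$. So the condition at $S$ is
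\begin{equation}\label{atS}
u+\rho_m\alpha+\rho'_1\beta\in\ell^\sharp(\psi).
\end{equation}

For active $i$, the condition at $\fa_i$ is the vanishing of
$$[z_1,y_i]_{\fa_i}=[u_1,y_i]_S+\sum_j\rho_j\Lambda_{ji}=[z_1,y_i]_S+\sum_j\rho_j(\Lambda'_{ij})^* .$$
If $i>1$, then $[z_1,y_i]_S=0$ by the condition at $\q(t',\sigma_i)$. The primes $\fc_j$ are treated symmetrically. So the remaining conditions are
\begin{align*}
\rho_i&=\rho_{i-1}\quad(i>1\text{ active}),&[u,\beta]&=\rho_1+\rho_m(1+\lambda),\\
\rho'_j&=\rho'_{j+1}\quad(j<m\text{ active}),&[u,\alpha]&=\rho'_m+\rho'_1(1+\lambda').
\end{align*}

If all indices are active, these conditions and \eqref{atS} amount to \eqref{triple}. If some index is inactive, then $\rho_m=\rho'_1=0$. In that case \eqref{atS} says that $u$ lies in the old $X_\psi^\sharp$. For each such $u$, the equations have exactly one solution $(\rho_i,\rho_i')$.
\end{proof}

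\begin{prop}\label{minimal}
There is a configuration such that $e'X_\psi=Y$ for all $\psi$, $\dim e_0X_\psi\le2$ for $\psi\ne1$, and $\dim e_0X_1\le4$. Under the hypothesis of Theorem \ref{B}, we can have $\dim e_0X_1\le3$.
\end{prop}

\begin{proof}
Take one character for each possible kernel, and treat them in order of increasing size of the kernel. For $\psi$ we use Proposition \ref{chain} with $\Gamma'=\ker\psi$. This does not affect the characters already treated.

Let $e$ be a minimal $*$-invariant idempotent of $R$. Put $X=eX_\psi^\sharp$ and $I=X\cap(U_0\otimes T)$. We take $h,h'\in eH_S$ and $(1-e)\lambda=1-e$, so that $(1-e)X_\psi^\sharp$ does not change. Unless stated otherwise, $\lambda=1$.

We make two observations. First, if $x\in X\setminus I$, then $x^t\notin U_0$ for at least two of the three types $t$. Every $R$-linear form on $U_S/U_0$ has the form $[\,\cdot\,,h]$, because $U_S$ is Lagrangian. Second, pairing the first condition of \eqref{triple} with $X$ gives
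\begin{equation}\label{orth}
\rho[\alpha,x]+\rho'[\beta,x]=0\qquad(x\in X).
\end{equation}

\emph{Case 1: $eR$ is a field and $\dim_{eR}X/I\ge2$.} Choose $\beta$ pairing nontrivially with $X$. Choose $x\in X\setminus I$ orthogonal to $\beta$, and then $\alpha$ of a different type with $[x,\alpha]\ne0$. The two linear forms on $X$ are independent, so \eqref{orth} gives $\rho=\rho'=0$. The new module is their common kernel, and the dimension drops by $2$.

\emph{Case 2: $eR$ is a field, $e\ne e_0$, and $\dim_{eR}X/I=1$.} Here $*$ acts nontrivially on $eR$, since $|\Delta|$ is odd. Take $x\in X\setminus I$, and choose $\alpha,\beta$ with $[x,\alpha]=[x,\beta]=e$. By \eqref{orth}, $\rho=\rho'$. A solution with $\rho\ne0$ can be scaled so that $\rho=e$. It then satisfies
$$u+\alpha+\beta\in\ell^\sharp(\psi),\qquad[u,\alpha+\beta]=e(\lambda+\lambda^*)+[\alpha,\beta]^* .$$
The first condition determines $u$ modulo $X$, and $\alpha+\beta$ is orthogonal to $X$. So $[u,\alpha+\beta]$ has at most one possible value, independent of $\lambda$. Choose $\lambda$ so that the second condition fails. Then $\rho=\rho'=0$ for every solution, and the new module is $I$.

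\emph{Case 3: $e=e_1+e_1^*$ with $e_1$ primitive, and $X\ne I$.} By Lemma \ref{odd}, there are $x\in e_1X$ and $y\in e_1^*X$ outside $I$. Choose $\alpha\in e_1H_S\otimes t$ and $\beta\in e_1^*H_S\otimes t'$, with $t\ne t'$, so that $[\alpha,y]\ne0$ and $[x,\beta]\ne0$.

Consider a solution in the $e_1$-component. By \eqref{orth}, $\rho=0$. Since $[u,\alpha]=0$ and $e_1\lambda'=e_1$, also $\rho'=0$. So this component becomes the kernel of $[\,\cdot\,,\beta]$ on $e_1X$, and its dimension drops by $1$. By Lemma \ref{odd}, so does that of the $e_1^*$-component.

Repeating these steps, we reach $e'X_\psi=Y$ and $\dim e_0X_\psi^\sharp\le\dim I_\psi+1$, where we use Lemma \ref{sharp}. The stated bounds follow from Lemma \ref{even} and the parities fixed in Section 4.
\end{proof}

\section{Ranks over abelian extensions}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
Take a configuration as in Proposition \ref{minimal}, and put $S'=S_1\cup\cQ$. At the places of $S_1$ take the local point $(r_0,s_0)$.

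At $\q\in\cQ$ of type $t_i$, where $i\in\{1,3,4\}$, take a point congruent to a unit multiple of $\bn_i$ at which $f_i$ has valuation $2[L_0:K]$. By compatibility, we can arrange that every $f_j$ has the same square class as $\xi_j$. Condition \eqref{artin} holds for these points.

Let $M=F(\sqrt{e'U_0})$. Then $V=\Hom(e'U_0,\F_2)$ has no nontrivial $\Delta$-invariant character. Let $g_i\in V$ send $\sum\rho_j\varpi_j$ to the coefficient of the identity in $\rho_i$.

Theorem \ref{primes} gives a point $(r,s)$ and primes $\p'_i\notin S$, generated by $\xi'_i=f_i(r,s)$. The classes $\xi_i'$ and $\xi_i$ agree at all places of $S'$. Moreover,
\begin{equation}\label{diag}
e'R\varpi_j\longrightarrow e'H^\ur_{\p'_i}\quad\text{is bijective for $j=i$ and zero for $j\ne i$.}
\end{equation}

Let $E=E_{r,s}$, and let $\Sel_\psi$ be the $\pi$-Selmer group of $E^\psi$ over $F$. By Lemmas \ref{lagr} and \ref{tate}, its local conditions are $\ell_v(\psi)$ at $v\in S'$, $H_{\p'_i}\otimes t_i$ at $\p_i'$, and the unramified condition elsewhere.

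\emph{We have $e'\Sel_\psi=0$.} Let $z\in e'\Sel_\psi$. The class $e'\varpi_i\otimes t'_i$ satisfies all the local conditions away from $\p'_i$. So it is orthogonal to $z$ at $\p_i'$. By \eqref{diag}, and because $t'_i\ne t_i$, the class $z$ is unramified at $\p'_i$. Hence $z\in e'X_\psi=Y$. Now \eqref{diag} and the conditions at the $\p'_i$ give $z=0$.

\emph{We have $\dim e_0\Sel_\psi\le\dim e_0X_\psi$.} By reciprocity, every $S'$-unit $u$ of $K$ satisfies
\begin{equation}\label{same}
(u,\xi_i')_{\p'_i}=\sum_{v\in S'}(u,\xi_i')_v=\sum_{v\in S'}(u,\xi_i)_v=(u,\xi_i)_{\p_i}.
\end{equation}
Write an element of $e_0\Sel_\psi$ as $z'=z_0+\sum\xi'_j\otimes\tau_j$, with $z_0\in e_0U_{S'}\otimes T$ and $\tau_j\in\{0,t_j\}$. By \eqref{same}, $\omega_A$ and $\omega_C$ are nonsquares at every $\p_i'$. So $\sum\tau_j=0$, exactly as in \eqref{degree}.

Put $z=z_0+\sum\xi_j\otimes\tau_j$. It agrees with $z'$ at $S'$, so it remains to check the conditions at the $\p_i$. The set $J=\{j:\tau_j\notin\{0,t_i\}\}$ has even cardinality and does not contain $i$. Modulo $\p'_i$, the point $(r,s)$ is a unit multiple of $\bn_i$. Hence $(z')^{t_i}$ has the same class at $\p'_i$ as the $S'$-unit
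$$u=z_0^{t_i}\prod_{j\in J}c_{ij}.$$
In the same way, $z^{t_i}$ has the class of $u$ at $\p_i$. The first class is trivial, so the second is trivial by \eqref{same}. Thus $z'\mapsto z$ embeds $e_0\Sel_\psi$ in $e_0X_\psi$.

\emph{Conclusion.} Since $E^\psi(F)[\pi]=T$, the subspace $E^\psi(F)/\pi$ of $\Sel_\psi$ has dimension $2+\rk_OE^\psi(F)$. For $\psi\ne1$ we have $\dim\Sel_\psi\le2$, so $E^\psi(F)$ is finite. By \eqref{decomp}, $\rk E(L)=\rk E(F)$.

From $e'\Sel_1=0$ we get $\rk E(F)=\rk E(K)$. This rank is at most $\dim e_0X_1-2$. So it is at most $2$, and at most $1$ in the situation of Theorem \ref{B}.

Finally, the $\p'_i$ can be taken outside any finite set, and $j(E)$ is not integral at them. So we obtain infinitely many $j$-invariants. By Lemma \ref{point}, all but finitely many of these curves have positive rank.
\end{proof}

\section{An example}

The following known obstruction (compare \cite{DD2}) shows that some hypothesis is needed in Theorem \ref{B}.

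Let $L'=\Q(\sqrt{-1},\sqrt{17})$. Every place of $\Q$ has an even number of places of $L'$ above it. So every elliptic curve $E/\Q$ has root number $+1$ over $L'$.

Assume that the $2$-primary Shafarevich--Tate groups of elliptic curves over $\Q$ are finite. Monsky's theorem \cite{Mo}, applied to four quadratic twists of $E$, then shows that $\rk E(L')$ is even. Hence no curve has rank $1$ over both $\Q$ and a field containing $L'$. Under this assumption, the curves that Theorem \ref{A} provides for $\Q(\zeta_{68})/\Q$ have rank exactly $2$, which is the least positive value possible.

\end{document}
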